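\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{subsection}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}
\newtheorem*{mainthm}{Main Theorem}

\newcommand{\Section}[1]{\section{#1}\setcounter{equation}{0}}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Bb}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Nn}{\mathcal N}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
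\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\formal}{\mathrm{formal}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}

\title{The path integral is the Borel sum of its formal path integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Expanding a path integral about a classical solution gives a formal power series, which usually diverges and often fails to be Borel summable. We show that the series attached to all the real classical solutions can be Borel-summed together, without ambiguity, and that the sum is exactly the analytically defined path integral. More precisely, the path integral is the Laplace transform of a distribution on the line that is real-analytic away from the classical actions, and the singularity contributed by a nondegenerate solution is the Borel transform of its series. We prove this for a charged particle on a compact real-analytic Riemannian manifold, in any dimension and for any time, and on complete manifolds when the Lagrangian is coercive. We also prove it for the $P(\phi)_2$ quantum field theory on a torus, with no restriction on the degree, the size or the number of wells of $P$. Both proofs reduce the path integral exactly, below any prescribed value of the action, to a finite-dimensional integral.
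\end{abstract}

\Section{Introduction}

Our aim is to show that Feynman's expansion determines the path integral exactly, both in quantum mechanics on a curved space and in an interacting quantum field theory.

In \cite{JF1}, Johnson-Freyd assigns to each nonfocal classical path $\gamma$ of a charged particle on a Riemannian manifold a \define{formal path integral} $U_\gamma$, given by a sum of Feynman diagrams. He proves that it is independent of coordinates and satisfies a composition law. He points out that the diagrams had not been compared rigorously with the analytic theory, and he sets aside the fact that the series generally diverge. These two issues belong together. A divergent series describes a function only up to errors smaller than every power of $\hbar$. In imaginary time such an error is larger than the entire contribution of every non-minimizing path. So it is not even clear what the expected formula
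\begin{equation}\label{hope}
  \text{path integral}\;=\sum_{\text{classical solutions }\gamma}U_\gamma
\end{equation}
should mean. Borel-summing each term separately does not work, because the Borel transform of one series can be singular at the action of another solution.

We give the right-hand side of \eqref{hope} a meaning by one linear rule, which extends Borel summation and involves no choices. We then prove that \eqref{hope} holds with no error term. The input consists of the coefficients, actions and Morse indices of the \emph{real} solutions. No complex solutions or Stokes constants are needed.

\subsection{Detailed outline of the paper}

Write the integrand as $e^{-\lambda\Aa}$, where $\Aa$ is the action. Thus $\lambda=(i\hbar)^{-1}$ in real time and $\lambda=\hbar^{-1}$ in imaginary time. Heuristically, integrating first over the level sets of $\Aa$ gives
\begin{equation}\label{density}
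  Z(\lambda)=\int e^{-\lambda\Aa(\varphi)}\,\dd\varphi=\int_\RR e^{-\lambda s}\,\widehat Z(s)\,\dd s,
  \qquad \widehat Z(s)=\int\delta\bigl(s-\Aa(\varphi)\bigr)\,\dd\varphi .
\end{equation}
One then expects $\widehat Z$ to be analytic except at critical values of $\Aa$. This picture goes back to Balian and Bloch \cite{BB} in quantum mechanics and to 't~Hooft \cite{tH} in field theory, and it is the basis of the physical arguments in \cite{SSV,BCDS}. For finite-dimensional integrals it is classical \cite{Mal}. In infinite dimensions the measure $\dd\varphi$ does not exist, and the Gaussian measures that replace it are mutually singular for different $\lambda$, so the last integral in \eqref{density} is undefined.

Section~\ref{sumsec} states the summation rule. We call $\sum U_\gamma$ Borel summable if some distribution of exponential growth, supported in a half-line, has as its singularities precisely the Borel transforms of the $U_\gamma$. There is at most one such distribution, and the sum is its Laplace transform. We then show that to prove \eqref{hope} it is enough to write $Z$, for each $R$, as a finite-dimensional analytic integral plus an error $O(|\lambda|^Ne^{-R\re\lambda})$ on a whole right half-plane. Such an error does not change $\widehat Z$ at all on $s<R$.

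In Section~\ref{qmsec} we construct these integrals in quantum mechanics by cutting paths into short pieces. For a piece of duration $\tau$, the Borel transform of $U_\gamma$ converges in a disc whose radius is at least of order $1/\tau$. So finitely many cuts suffice for any given $R$.

In Section~\ref{qftsec} we treat the $P(\phi)_2$ model by integrating out the high Fourier modes. The obstacle is that $\lambda$ must be continued past the imaginary axis. The Gaussian weight then requires one contour of integration, and the interaction requires another. We use coordinates localized in both position and frequency, and bend each coordinate contour from the first direction to the second, at a distance that grows slowly with the frequency. The resulting product of complex measures has total variation bounded uniformly in the ultraviolet cutoff.

Together, Theorems~\ref{qmthm} and~\ref{qftthm} give:

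\begin{mainthm}
Let $Z(\lambda)$ be one of the following.
\begin{enumerate}
\item[(A)] The propagator between two points, for any time $t>0$, of a real-analytic Lagrangian $L=\frac12|v|^2+b(v)+c$ on a connected complete real-analytic Riemannian manifold, where $L\ge\epsilon|v|^2-C$ for some $\epsilon>0$ and $C$. (The inequality is automatic on a compact manifold.)
\item[(B)] The partition function, or an unnormalized moment of the Fourier modes, of the $P(\phi)_2$ model on a square torus of any size.
\end{enumerate}
Then $Z$ is the Laplace transform of a distribution that is supported in a half-line and is real-analytic off the discrete set of actions of real classical solutions. If these solutions are nondegenerate, then $\sum_\gamma U_\gamma$ is Borel summable in the sense of Definition~\ref{sumdef}, and its sum is exactly $Z$.
\end{mainthm}

Nondegeneracy holds for almost every endpoint in (A), by Sard's theorem, and for a generic position-dependent linear term of $P$ in (B), by the Sard--Smale theorem. In Section~\ref{corsec} we draw consequences for a single series. It is Borel summable in the usual sense when there is no other real solution, and it is not when the next solution has odd index, as in the double-well $\phi^4_2$ model on a small torus.

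The closest rigorous results we know are the following. With one degree of freedom and at fixed energy there is the exact WKB method \cite{Vor,DDP}, which relies on ordinary differential equations. On $\RR^d$, Harg\'e \cite{Har} proves Borel summability of heat kernel and partition function expansions for classes of potentials built from Fourier transforms of measures. On analytic manifolds, Li, Li and Tang \cite{LLT} prove that the Borel transform of the heat kernel expansion between nearby points converges near the origin, and study Kontsevich's conjecture that its singularities come from complex geodesics. When $b=c=0$, the location of the real singularities can also be seen from the relation between heat and wave kernels \cite{Kan} and the propagation of analytic singularities. In field theory, Eckmann, Magnen and S\'en\'eor \cite{EMS} prove Borel summability of the weak-coupling expansion for quartic $P$, even in infinite volume. That expansion involves a single classical solution. For the double well on a torus, Gess, Seong and Tsatsoulis \cite{GST} prove that the expansion about the minima is asymptotic. We know of no earlier proof that an interacting field theory with several classical solutions is recovered exactly from their Feynman diagrams.

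Two limitations should be stated. First, in (A) we define $U_\gamma$ by transport equations and the composition law. Lemma~\ref{unique} identifies this with any diagrammatic definition that satisfies the composition law and Schr\"odinger's equation. For Johnson-Freyd's diagrams the latter is proved for the flat metric in \cite{JF2} and asserted in general in \cite{JF1}. We do not reprove it, and our theorems do not depend on it. Second, $c$ is the potential energy in imaginary time and its negative in real time. So confining polynomial potentials on $\RR^d$ are covered only in imaginary time.

Three questions are not treated here:
\begin{enumerate}
\item Does the analogous statement hold for $\phi^4$ theory on a three-dimensional torus?
\item What becomes of $\widehat Z$ for a multi-well $P$ as the volume tends to infinity?
\item Is there an exact summation rule for the real-time quartic oscillator, whose action is unbounded below?
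\end{enumerate}

\Section{Summing over classical solutions}\label{sumsec}

In Section~\ref{rulesub} we define the sum of a family of formal path integrals. In Section~\ref{modelsub} we give the finite-dimensional criterion used in the rest of the paper. For functions of real variables, ``analytic'' means real-analytic.

\subsection{The summation rule}\label{rulesub}

A \define{formal term} of action $S\in\RR$ and index $\eta\in\ZZ_{\ge0}$ is an expression
\[
  U=(-i)^\eta\,e^{-\lambda S}\sum_{k\ge0}u_k\lambda^{-\nu-k},\qquad u_k\in\RR,\quad \nu\in\tfrac12\ZZ .
\]
The basic example is the stationary phase expansion of a finite-dimensional integral at a nondegenerate critical point $p$, for $\lambda=(i\hbar)^{-1}$ and $\hbar\downarrow0$. As in \cite{JF1}, we denote it by $\int_p^{\formal}$.

For $\nu>0$ define the locally integrable functions
\[
  Y_\nu(s)=\frac{s_+^{\nu-1}}{\Gamma(\nu)},\qquad
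  \widetilde Y_\nu(s)=\begin{cases}\sin(\pi\nu)\,Y_\nu(-s),&\nu\notin\ZZ,\\[2pt]
  -\dfrac{s^{\nu-1}\log|s|}{\pi\,\Gamma(\nu)},&\nu\in\ZZ.\end{cases}
\]
For $\nu\le0$ define distributions by $Y_\nu=Y_{\nu+1}'$ and $\widetilde Y_\nu=\widetilde Y_{\nu+1}'$. Let $Y^\eta_\nu$ be $(-1)^{\lfloor\eta/2\rfloor}Y_\nu$ for even $\eta$, and $(-1)^{\lfloor\eta/2\rfloor}\widetilde Y_\nu$ for odd $\eta$. These are chosen so that their Fourier transforms satisfy
\begin{equation}\label{fourier}
  \int e^{-\lambda s}\,Y^\eta_\nu(s)\,\dd s=(-i)^\eta\lambda^{-\nu}\qquad\text{for }\lambda=(i\hbar)^{-1},\ \hbar>0 .
\end{equation}
The \define{Borel transform} of $U$ is
\[
  \Bb U(s)=\sum_{k\ge0}u_k\,Y^\eta_{\nu+k}(s-S).
\]
We say that it \define{converges} if $|u_k|\le C^{k+1}k!$. It is then a distribution near $S$. For $\eta=0$ this is the usual Borel transform.

\begin{defn}\label{sumdef}
Let $(U_\gamma)$ be a family of formal terms with actions $S_\gamma$, finitely many below each level. We call $\sum U_\gamma$ \define{Borel summable} if every $\Bb U_\gamma$ converges and there is a distribution $\widehat Z$ on $\RR$ such that:
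\begin{enumerate}
\item the support of $\widehat Z$ is bounded below, and $e^{-\lambda_0s}\widehat Z$ is tempered for some $\lambda_0$;
\item for every $s_0\in\RR$, the distribution $\widehat Z-\sum_{S_\gamma=s_0}\Bb U_\gamma$ is analytic near $s_0$.
\end{enumerate}
Its \define{Borel sum} is $Z(\lambda)=\int e^{-\lambda s}\widehat Z(s)\,\dd s$, for $\re\lambda>\lambda_0$.
\end{defn}

The sum is unique, since the difference of two such distributions is analytic on $\RR$ and vanishes on a half-line. One computes $\widehat Z$ from left to right. Start with zero. On reaching an action $s_0$, subtract $\sum_{S_\gamma=s_0}\Bb U_\gamma$, continue analytically across $s_0$, and add the subtracted terms back. Then continue analytically to the next action. For a single term of index zero this is ordinary Borel summation, with the growth condition imposed on an iterated primitive of the Borel transform.

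\subsection{Finite-dimensional models}\label{modelsub}

Call a function of $\lambda$ \define{$R$-negligible} if, on some right half-plane, it is holomorphic and $O(|\lambda|^Ne^{-R\re\lambda})$ for some $N$. By the Paley--Wiener--Schwartz theorem, these are exactly the Laplace transforms of distributions of exponential growth supported in $[R,\infty)$.

\begin{defn}\label{modeldef}
A \define{model of $Z$ below $R>0$} consists of a relatively compact open set $Q$ in an analytic Riemannian manifold, a proper analytic map $f:Q\to[0,R)$, a bounded analytic function $\alpha:Q\times[0,R]\to\RR$, and an integer $j\ge0$, such that
\[
  Z(\lambda)-\lambda^{j+1}\int_Q\int_0^Re^{-\lambda(f(x)+\zeta)}\,\alpha(x,\zeta)\,\dd\zeta\,\dd x
\]
is $R$-negligible. To a nondegenerate critical point $p$ of $f$ the model assigns the formal term
\[
  U_p=\lambda^j\int_p^{\formal}e^{-\lambda f(x)}\sum_{k\ge0}\partial_\zeta^k\alpha(x,0)\,\lambda^{-k}\,\dd x .
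\]
\end{defn}

Call a function $F$ \define{tame} at $s_0$ if, for small $\sigma>0$, each of $F(s_0\pm\sigma)$ is a polynomial in $\log\sigma$ whose coefficients are convergent Puiseux series in $\sigma$. A function that is tame at $s_0$ and smooth near $s_0$ is analytic there, because both expansions must equal its Taylor series.

We use the following theorem of Comte, Lion and Rolin \cite{CLR}. If $X\subset\RR\times\RR^n$ is bounded and subanalytic, then the volume of the fiber $X_s$ is a polynomial in finitely many globally subanalytic functions of $s$ and their logarithms. Such functions of one variable have convergent Puiseux expansions, so the volume is tame at every point.

\begin{prop}\label{modelprop}
Suppose that $Z$ has a model below $R$. Then $Z$ is the Laplace transform of a distribution $\widehat Z$ supported in $[0,\infty)$. The critical values of $f$ do not accumulate below $R$, and for each $s_0<R$:
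\begin{enumerate}
\item an iterated primitive of $\widehat Z$ is tame at $s_0$;
\item if $s_0$ is not a critical value of $f$, then $\widehat Z$ is analytic near $s_0$;
\item if all critical points $p$ with $f(p)=s_0$ are nondegenerate, then each $\Bb U_p$ converges, and $\widehat Z-\sum_p\Bb U_p$ is analytic near $s_0$.
\end{enumerate}
\end{prop}

\begin{proof}
The function $Z$ is $0$-negligible, so $\widehat Z$ exists. On $s<R$ we have $\widehat Z=F^{(j+1)}$, where
\begin{equation}\label{Fdef}
  F(s)=\int_{f\le s}\alpha\bigl(x,s-f(x)\bigr)\,\dd x .
\end{equation}
An analytic function has finitely many critical values on a compact set, so those of $f$ do not accumulate below $R$. For $s$ near $s_0$ the domain in \eqref{Fdef} stays in a compact set. Cut that set into finitely many semianalytic pieces lying in charts. Then $F$ is a signed sum of volumes of regions under graphs, so it is tame. This proves 1.

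Let $D$ be a domain with smooth boundary and let $\psi$ be a smooth function. Suppose that $f$ and $f|_{\partial D}$ have no critical points on $\overline D\cap\operatorname{supp}\psi\cap\{f=s_0\}$. Then
\begin{equation}\label{smoothpart}
  s\mapsto\int_{D\cap\{f\le s\}}\psi(x)\,\alpha(x,s-f(x))\,\dd x\quad\text{is smooth near }s_0,
\end{equation}
as one sees by using $f$ and a defining function of $D$ as local coordinates. With tameness, this proves 2.

For 3, let $D_p$ be a small ball about $p$ in analytic Morse coordinates, so that $s_0$ is not a critical value of $f|_{\partial D_p}$. Let $F_p$ be the contribution of $D_p$ to \eqref{Fdef}. Each $F_p$ is tame. The function $F-\sum_pF_p$ is tame, and smooth by \eqref{smoothpart}, hence analytic.

Insert into $F_p$ smooth cutoffs in $x$ and in $\zeta=s-f(x)$, equal to $1$ near $p$ and near $0$. This changes $F_p$ by a function smooth near $s_0$. The result is real and compactly supported. By stationary phase, its Fourier transform at $\lambda=(i\hbar)^{-1}$ has the asymptotic expansion
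\[
  \lambda^{-j-1}U_p=(-i)^\eta e^{-\lambda s_0}\sum_ku_k\lambda^{-\nu-k},\qquad\nu=\tfrac12\dim Q+1 .
\]
By \eqref{fourier}, the function $F_p-\sum_{k<N}u_kY^\eta_{\nu+k}(s-s_0)$ has as many continuous derivatives near $s_0$ as we like, once $N$ is large.

Now compare with the convergent expansions of $F_p$ on the two sides of $s_0$. Up to signs and a factor of $\pi$, the numbers $u_k/\Gamma(\nu+k)$ are:
\begin{itemize}
\item the coefficients of the half-integer powers on one side, if $\nu\notin\ZZ$;
\item the coefficients of the logarithmic terms, if $\nu\in\ZZ$ and $\eta$ is odd;
\item the differences between the right and left coefficients of the integer powers of $s-s_0$, if $\nu\in\ZZ$ and $\eta$ is even.
\end{itemize}
In each case they grow at most geometrically. So $\sum_ku_kY^\eta_{\nu+k}(s-s_0)$ converges. Its difference from $F_p$ is tame and smooth, hence analytic.

Finally, differentiate $j+1$ times. We have $Y_\mu'=Y_{\mu-1}$, and $\widetilde Y_\mu'-\widetilde Y_{\mu-1}$ is either zero or the monomial $-s^{\mu-2}/(\pi\Gamma(\mu))$. These monomials add up to an analytic function, which proves 3.
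\end{proof}

\Section{The propagator is the Borel sum over classical paths}\label{qmsec}

Let $\Nn$ be a connected complete analytic Riemannian manifold of dimension $d$. Let $b$ be an analytic one-form, identified with a vector field, and let $c$ be an analytic function. We assume that $L=\frac12|v|^2+b(v)+c$ satisfies $L\ge\epsilon|v|^2-C$. We also fix a bounded analytic function $\kappa$. It allows for the multiple of the scalar curvature by which quantization conventions differ, and the reader may take it to be zero. All these data are real. Put
\[
  \Ll_\lambda=\frac1{2\lambda}(\nabla+\lambda b)^2-\lambda c+\frac\kappa\lambda .
\]
At $\lambda=(i\hbar)^{-1}$, the equation $\partial_t\psi=\Ll_\lambda\psi$ is Schr\"odinger's equation for $\widehat H=\frac12(-i\hbar\nabla-b)^2-c-\hbar^2\kappa$. For $\re\lambda>0$, let $U(t,y,x;\lambda)$ be the kernel of $e^{t\Ll_\lambda}$, with initial point $y$ and final point $x$.

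\begin{thm}\label{qmthm}
Fix $t>0$ and $x,y\in\Nn$. For all $\re\lambda>0$, the function $Z(\lambda)=U(t,y,x;\lambda)$ is the Laplace transform of a distribution $\widehat Z$ supported in a half-line. The actions of the classical paths of duration $t$ from $y$ to $x$ form a closed discrete set, off which $\widehat Z$ is analytic. If all such paths of action $s_0$ are nonfocal, then their Borel transforms converge and $\widehat Z-\sum_{S_\gamma=s_0}\Bb U_\gamma$ is analytic near $s_0$.

In particular, if all the classical paths are nonfocal, then $U(t,y,x;\lambda)$ is the Borel sum of $\sum_\gamma U_\gamma$.
\end{thm}

If $\widehat H$ is essentially self-adjoint on $C_c^\infty$, for instance if $\Nn$ is compact, then $e^{t\Ll_\lambda}\to e^{-it\widehat H/\hbar}$ strongly as $\lambda\to(i\hbar)^{-1}$, by the Trotter--Kato theorem. So for every $\hbar>0$ the unitary propagator is the boundary value of the Borel sum.

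Section~\ref{qmdefs} defines $U$ and $U_\gamma$. Section~\ref{shortsub} compares them for short times, and Section~\ref{qmproof} composes the short steps. Adding a constant to $c$ multiplies $U$ and every $U_\gamma$ by the same exponential, so from now on we assume
\begin{equation}\label{coercive}
  L\ge\epsilon|v|^2+1 .
\end{equation}
Then every path of duration $\tau$ from $y$ to $x$ has action at least $\epsilon\dist(x,y)^2/\tau$.

\subsection{The exact and the formal propagators}\label{qmdefs}

Put $W=c-\frac12|b|^2$. Taking $v=-b$ in \eqref{coercive} gives $W\ge1+\epsilon|b|^2$. We define $-\Ll_\lambda$ as the operator of the form
\[
  \mathfrak q(\psi)=\frac1{2\lambda}\|\nabla\psi\|^2-i\im\int(b\cdot\nabla\psi)\,\bar\psi+\int\Bigl(\lambda W-\frac\kappa\lambda\Bigr)|\psi|^2,
\]
on the completion of $C_c^\infty$ for the squared norm $\|\nabla\psi\|^2+\int W|\psi|^2$.

\begin{lemma}\label{apriori}
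Let $\delta>0$. On $\re\lambda\ge\delta$ we have $\|e^{t\Ll_\lambda}\|\le e^{\mu t}$, with $\mu$ independent of $\lambda$. For fixed $t>0$, the kernel $U$ is continuous in $(x,y)$, holomorphic in $\lambda$, and $O(|\lambda|^N)$ on this half-plane, locally uniformly in $(x,y)$.
\end{lemma}

\begin{proof}
Let $\mu=\sup|\kappa|/\delta$ and $\mathfrak q'=\mathfrak q+\mu\|\cdot\|^2$. Then
\[
  \re\mathfrak q'(\psi)\ge\delta\Bigl(\frac{\|\nabla\psi\|^2}{2|\lambda|^2}+\int W|\psi|^2\Bigr),
  \qquad|\mathfrak q'(\psi)|\le C|\lambda|^2\re\mathfrak q'(\psi).
\]
So we have a holomorphic family of closed sectorial forms. By \cite[Chapters VII and IX]{Kato}, $e^{t(\Ll_\lambda-\mu)}$ is holomorphic in $\lambda$, and is a holomorphic contraction semigroup for $|\arg t|<C^{-1}|\lambda|^{-2}$. Cauchy's estimate in $t$ gives $\|\Ll_\lambda^ke^{t\Ll_\lambda/2}\|\le C_k|\lambda|^{2k}$.

Now $\Delta-2\lambda\Ll_\lambda$ is a first-order operator whose coefficients are polynomial in $\lambda$. Interior elliptic estimates and Sobolev's inequality therefore bound $e^{t\Ll_\lambda/2}$, as a map from $L^2$ to $C^1$ of a compact set, by a power of $|\lambda|$. The same holds for the adjoint. Composing the two halves proves the claim.
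\end{proof}

For a nonfocal classical path $\gamma$, let $S=S_\gamma(t,y,x)$ be Hamilton's principal function and $\eta$ the Morse index. Let $J=|\det\partial_x\partial_yS|^{1/2}$, computed in orthonormal frames. Put
\[
  D=\partial_t+(\nabla_xS-b)\cdot\nabla_x,\qquad\Pi=J^{-1}\bigl(\tfrac12\Delta_x+\kappa\bigr)J .
\]
Thus $D$ differentiates along the classical paths issuing from $y$. The Hamilton--Jacobi equation for $S$ and Van Vleck's continuity equation for $J^2$ give
\begin{equation}\label{conjugated}
  (\partial_t-\Ll_\lambda)\bigl(e^{-\lambda S}Ju\bigr)=e^{-\lambda S}J\,\bigl(Du-\lambda^{-1}\Pi u\bigr).
\end{equation}
So the formal term
\begin{equation}\label{Ugamma}
  U_\gamma=(-i)^\eta\Bigl(\frac\lambda{2\pi}\Bigr)^{d/2}e^{-\lambda S}J\sum_{k\ge0}u_k\lambda^{-k},\qquad u_0=1,
\end{equation}
satisfies Schr\"odinger's equation if and only if $Du_k=\Pi u_{k-1}$ for all $k\ge1$.

Call $\gamma$ \define{short} if no two of its times are conjugate. For short $\gamma$, define $u_k$ by integrating $\Pi u_{k-1}$ along $\gamma$ from time $0$. (There is no singularity at time $0$; see Lemma~\ref{gevrey}.) For any nonfocal $\gamma$, cut it into short pieces $\gamma_1,\dots,\gamma_n$ at points $q_1,\dots,q_{n-1}$, and set
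\begin{equation}\label{complaw}
  U_\gamma=\int^{\formal}U_{\gamma_1}\cdots U_{\gamma_n}\,\dd q_1\cdots\dd q_{n-1}.
\end{equation}
This is the standard WKB series of the propagator, continued through caustics \cite{MF}. It does not depend on the cuts, and it satisfies Schr\"odinger's equation and the composition law. Those two properties characterize it:

\begin{lemma}\label{unique}
Let $(U'_\gamma)$ be a family of the form \eqref{Ugamma}, indexed by the nonfocal classical paths, with coefficients smooth in $(t,y,x)$. If it satisfies Schr\"odinger's equation and the composition law \eqref{complaw}, then $U'_\gamma=U_\gamma$.
\end{lemma}

\begin{proof}
By \eqref{complaw} it suffices to treat short paths. Suppose the coefficients agree below order $k$ for all short paths, and let $w(\gamma)=u_k'-u_k$. The transport equation shows that $w$ does not change when a path is prolonged at its final end. The composition law shows that $w(\gamma)=w(\gamma_1)+w(\gamma_2)$ when $\gamma$ is cut in two. Hence $w(\gamma_2)=0$. Every short path arises as such a $\gamma_2$, since it can be prolonged slightly backward.
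\end{proof}

\subsection{Short times}\label{shortsub}

The first lemma is a version of Hadamard's majorant argument; compare \cite{LLT}. What matters for us is the factor $\tau^k$.

\begin{lemma}\label{gevrey}
Let $\Kk\subset\Nn$ be compact. There are $r,\tau_0,C>0$ with the following properties. For $y$ near $\Kk$, $\dist(x,y)<r$ and $0<\tau\le\tau_0$, there is a unique classical path of duration $\tau$ from $y$ to $x$ with $\tau|\dot\gamma(0)|<2r$, and it is short. The functions $\tau S$ and $\tau^{d/2}J$ are analytic up to $\tau=0$. On a fixed complex neighborhood of this set of pairs $(y,x)$,
\[
  |u_k(\tau,y,x)|\le(C\tau)^kk!\,.
\]
\end{lemma}

\begin{proof}
Reparameterize paths by $[0,1]$. They become classical for $\frac12|v|^2+\tau b(v)+\tau^2c$, with action $\tau S$ and initial velocity $w=\tau\dot\gamma(0)$. The endpoint $x$ is analytic in $(\tau,y,w)$ and equals $\exp_yw$ at $\tau=0$. So $(\tau,y,w)$ are analytic coordinates near $\tau=0$, $w=0$. This gives existence and uniqueness. Applied to subpaths, it gives shortness. Since $\partial_y(\tau S)=-w-\tau b(y)$, we have $\tau^{d/2}J=|\det\partial w/\partial x|^{1/2}$.

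In these coordinates the path is $\sigma\mapsto(\sigma\tau,y,\sigma w)$, so
\[
  u_k(\tau,y,w)=\tau\int_0^1(\Pi u_{k-1})(\sigma\tau,y,\sigma w)\,\dd\sigma .
\]
Here $\Pi$ is a second-order operator in $w$. Its coefficients are holomorphic and bounded for small complex $\tau$, for $w$ in a polydisc of radius $\rho\le1$, and for $y$ in a complex neighborhood of a given point of $\Kk$. We claim that
\[
  \sup_{|w|\le\rho-\delta}|u_k|\le\frac{(C|\tau|)^k}{k!}\Bigl(\frac k\delta\Bigr)^{2k},\qquad0<\delta<\rho .
\]
For $k=1$ this is clear. For $k>1$, use the claim for $k-1$ with $\delta(k-1)/k$ in place of $\delta$, and Cauchy's estimate with radius $\delta/k$. This bounds $\Pi u_{k-1}$ by $C^k|\tau|^{k-1}(k/\delta)^{2k}/(k-1)!$. Integration supplies the factor $|\tau|/k$. To finish, take $\delta=\rho/2$ and use $k^{2k}\le e^{2k}k!^2$.
\end{proof}

Fix $R>0$. Shrink $\tau_0$ so that $C\tau_0R\le\frac14$ and $\epsilon r^2/(8\tau_0)\ge R$. Then $\hat u(\zeta)=\sum_ku_k\zeta^k/k!$ is holomorphic and bounded for $|\zeta|\le2R$, as are its derivatives in $x$. Let $\chi(y,x)$ be a smooth cutoff, equal to $1$ for $\dist(x,y)\le r/2$ and supported in $\dist(x,y)<r$. Let $E_\tau$ be the operator with kernel
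\begin{equation}\label{parametrix}
  \chi\,\Bigl(\frac\lambda{2\pi}\Bigr)^{d/2}e^{-\lambda S}JA,\qquad A=\lambda\int_0^Re^{-\lambda\zeta}\hat u(\zeta)\,\dd\zeta .
\end{equation}

\begin{lemma}\label{onestep}
For $0<\tau\le\tau_0$ and $\re\lambda\ge1$, in the operator norm on $L^2(\Nn)$,
\[
  \|E_\tau1_\Kk\|\le C|\lambda|^N,\qquad\|(e^{\tau\Ll_\lambda}-E_\tau)1_\Kk\|\le C|\lambda|^Ne^{-R\re\lambda}.
\]
\end{lemma}

\begin{proof}
The kernel \eqref{parametrix} is at most $C|\lambda|^N\tau^{-d/2}e^{-\epsilon\dist(x,y)^2/\tau}$ in absolute value. Schur's test gives the first bound, uniformly in $\tau$.

The transport equations say that $D\hat u(\zeta)=\int_0^\zeta\Pi\hat u$. Integrating by parts in $\zeta$, we get
\[
  DA-\lambda^{-1}\Pi A=-e^{-\lambda R}\int_0^R\Pi\hat u\,\dd\zeta .
\]
By \eqref{conjugated}, the part of the kernel of $(\partial_\tau-\Ll_\lambda)E_\tau$ in which $\chi$ is not differentiated is therefore at most
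\[
  C|\lambda|^Ne^{-R\re\lambda}\,\tau^{-d/2}e^{-\epsilon\dist(x,y)^2/\tau}.
\]
Where $\chi$ is differentiated we have $S\ge\epsilon r^2/(4\tau)\ge R+\epsilon r^2/(8\tau)$. The second summand absorbs all negative powers of $\tau$. Hence $\|(\partial_\tau-\Ll_\lambda)E_\tau1_\Kk\|\le C|\lambda|^Ne^{-R\re\lambda}$, uniformly in $\tau$.

As $\tau\to0$ we have $\hat u\to1$ and $\tau S=\frac12\dist^2+O(\tau\dist+\tau^2)$, while $\tau^{d/2}J\to1$ on the diagonal. So the kernel is a multiple of a Gaussian approximate identity, and $E_\tau1_\Kk\to(1-e^{-\lambda R})1_\Kk$ strongly. The range of $E_\tau1_\Kk$ lies in $C_c^\infty$, so Duhamel's formula applies. With Lemma~\ref{apriori} it gives the second bound.
\end{proof}

\subsection{Proof of Theorem~\ref{qmthm}}\label{qmproof}

Fix $R>0$ and endpoints $y_0,x_0$. Let $B$ be the open unit ball about $y_0$. Let $\Kk$ be a closed ball about $y_0$ of radius greater than both $1+(Rt/\epsilon)^{1/2}$ and $\dist(x_0,y_0)$. Take a large even $n$ with $\tau=t/n\le\tau_0$, and put $F_i=(E_\tau1_\Kk)^i1_B$.

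For $1\le i\le n$, the kernel of $F_i$ has compact support and is $O(|\lambda|^Ne^{-\re\lambda\,\epsilon\dist(x,y)^2/t})$. So $(1-1_\Kk)F_i$ is $R$-negligible in operator norm. By Lemma~\ref{onestep}, so is
\[
  e^{\tau\Ll_\lambda}F_i-F_{i+1}=e^{\tau\Ll_\lambda}(1-1_\Kk)F_i+(e^{\tau\Ll_\lambda}-E_\tau)1_\Kk F_i,\qquad0\le i<n.
\]
Hence $e^{t\Ll_\lambda}1_B-F_n$ is $R$-negligible in operator norm.

This also holds pointwise. For $y\in B$, the kernel of the difference is continuous and locally uniformly $O(|\lambda|^N)$, by Lemma~\ref{apriori}. After division by $\lambda^{N+2}$, its inverse Laplace transform is continuous in $(s,y,x)$. For $s<R$ it vanishes when paired with test functions of $y$ and $x$, so it vanishes identically.

Put $q_0=y_0$ and $q_n=x_0$. The kernel of $F_n$ at $(y_0,x_0)$ is an integral over those $q\in\Kk^{n-1}$ whose consecutive points are at distance less than $r$. Its phase is
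\[
  f(q)=\sum_{i=1}^nS(\tau,q_{i-1},q_i)\ge0 .
\]
The region $f\ge R$ gives a negligible contribution. On $Q=\{f<R\}$ we have
\[
  \dist(q_i,y_0)^2<Rt/\epsilon,\qquad\dist(q_{i-1},q_i)^2<R\tau/\epsilon\le r^2/8 .
\]
So all cutoffs equal $1$ on $Q$, and $f:Q\to[0,R)$ is proper.

Let $A_i,\hat u_i,J_i$ belong to the $i$th step, and let $*$ denote convolution on $\zeta\ge0$. Integrating by parts $n-1$ times gives, uniformly on $Q$,
\[
  A_1\cdots A_n=\lambda\int_0^Re^{-\lambda\zeta}\,\partial_\zeta^{n-1}(\hat u_1*\cdots*\hat u_n)\,\dd\zeta+O\bigl(|\lambda|^ne^{-R\re\lambda}\bigr).
\]
We have thus found a model of $Z$ below $R$, with
\[
  j=nd/2,\qquad\alpha=(2\pi)^{-j}J_1\cdots J_n\,\partial_\zeta^{n-1}(\hat u_1*\cdots*\hat u_n).
\]
The series $\lambda^je^{-\lambda f}\sum_k\partial_\zeta^k\alpha(q,0)\lambda^{-k}$ is the product of the formal terms \eqref{Ugamma} of the $n$ steps.

It remains to identify the critical points. They are the broken classical paths whose momenta match at the cuts, so they are classical paths of action less than $R$ \cite[Section 4.1]{JF1}. Conversely, a classical path from $y_0$ to $x_0$ of action less than $R$ stays in $\Kk$, and $\epsilon|\dot\gamma|^2\le R/t$ at some time. Conservation of $\frac12|\dot\gamma|^2-c$ then bounds its speed independently of $n$. So for large $n$ its pieces are the paths of Lemma~\ref{gevrey}, and it is a critical point of $f$.

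The Hessian of $f$ is the second variation of the action restricted to broken Jacobi fields. It has the same index and nullity as the full second variation \cite[Section 2.4]{JF1}. So nondegenerate critical points are nonfocal paths, and by \eqref{complaw} the model assigns to them the formal terms $U_\gamma$.

Since $R$ is arbitrary, Proposition~\ref{modelprop} gives the statements about $\widehat Z$. By Lemma~\ref{apriori}, $e^{-\delta s}\widehat Z$ is tempered for every $\delta>0$. So the Laplace representation holds on all of $\re\lambda>0$.\qed

\Section{The $P(\phi)_2$ integral is the Borel sum over classical fields}\label{qftsec}

Let $\TT=(\RR/\ell\ZZ)^2$ and $\Cc=(1-\Delta)^{-1}$. Since $\ell$ is arbitrary, taking the mass to be $1$ loses nothing. Let $P(x,\phi)=\sum_{l\le n}p_l(x)\phi^l$, where $n\ge4$ is even, the $p_l$ are smooth and real, and $p_n$ is a positive constant. Primes denote derivatives in $\phi$, and we suppress $x$. The action is
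\[
  \Aa(\phi)=\tfrac12\|\phi\|_{H^1}^2+V(\phi),\qquad
  \|\phi\|_{H^1}^2=\int_\TT|\nabla\phi|^2+|\phi|^2,\qquad V(\phi)=\int_\TT P(\phi).
\]
A \define{classical field} is a real critical point of $\Aa$ in $H^1$. It is smooth.

Let $\Phi$ be the Gaussian field of covariance $\Cc$, and let $O$ be a real polynomial in finitely many Fourier coefficients of the field. For $\lambda>0$ put $g=\lambda^{-1/2}$. Nelson's construction \cite{Nel,Sim} defines
\[
  Z(\lambda)=\EE\Bigl[O(g\Phi)\exp\Bigl(-\lambda\sum_lg^l\int_\TT p_l\,\wick{\Phi^l}\Bigr)\Bigr].
\]

Let $\phi$ be a classical field whose Hessian $1-\Delta+P''(\phi)$ is invertible, with index $\eta$ and Green's function $G_\phi$. Its formal path integral is
\begin{equation}\label{Uphi}
  U_\phi=(-i)^\eta e^{-\lambda\Aa(\phi)}\,\bigl|{\det}_2\bigl(1+\Cc P''(\phi)\bigr)\bigr|^{-1/2}
  \sum_\Gamma\frac{\lambda^{\chi(\Gamma)-1}\ev(\Gamma)}{|\Aut\Gamma|}.
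\end{equation}
Here $\det_2$ is the Carleman--Fredholm determinant and $\chi$ is the Euler characteristic. Each graph has one marked vertex, of any valence, carrying the corresponding derivative of $O$ at $\phi$. Every other vertex has valence $l\ge3$, carries $-P^{(l)}(\phi(x))$, and is integrated over $\TT$. Edges carry $G_\phi$, except that an edge from an unmarked vertex to itself carries $(G_\phi-\Cc)(x,x)$.

\begin{thm}\label{qftthm}
For large $\lambda$, the function $Z$ is the Laplace transform of a distribution $\widehat Z$ supported in a half-line. The actions of the classical fields form a finite set, off which $\widehat Z$ is analytic. Far to the right, $\widehat Z$ extends holomorphically, with exponential growth, to a sector about the real axis. If all classical fields of action $s_0$ are nondegenerate, then their Borel transforms converge and $\widehat Z-\sum_{\Aa(\phi)=s_0}\Bb U_\phi$ is analytic near $s_0$.

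In particular, if all classical fields are nondegenerate, then $Z$ is the Borel sum of $\sum_\phi U_\phi$.
\end{thm}

Section~\ref{bentsub} introduces the contour, and Section~\ref{wicksub} estimates Wick powers on it. Section~\ref{highsub} shows that the integral over the high modes is Borel summable. Section~\ref{qftproof} deals with the low modes. After adding a constant to $P$, we assume $P\ge0$.

\subsection{A bent contour}\label{bentsub}

Choose smooth, real, even functions $\chi_k$ on $\RR^2$ with $\sum_{k\ge0}\chi_k^2=1$. We take $\chi_0$ supported in $|p|\le2$, and $\chi_k(p)=\chi_1(2^{1-k}p)$ supported in $2^{k-1}\le|p|\le2^{k+1}$ for $k\ge1$. Let $D_k(x-x')$ be the kernel of $\chi_k(-i\nabla)\,\Cc^{1/2}$. By Poisson summation,
\[
  |D_k(x)|\le C2^k(1+2^k|x|)^{-3}.
\]

Let $J_k$ be the regular grid of $N_k\times N_k$ points in $\TT$, where $N_k=2^kN_0$ and $N_0$ is an even integer with $2\pi N_0/\ell>4$. Let $J$ be the disjoint union of the $J_k$, and write $k(a)=k$ for the \define{level} of $a\in J_k$. For $z\in\ell^2(J)$ put
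\[
  (T_kz)(x)=\frac\ell{N_k}\sum_{a\in J_k}z_aD_k(x-a),\qquad T=\sum_kT_k .
\]
Riemann sums over $J_k$ are exact on frequencies $|p|\le2^{k+2}$. Hence $T_kT_k^t=\chi_k^2\,\Cc$ and $TT^t=\Cc$, where $t$ denotes the transpose for the bilinear $L^2$ pairing. With $|z|$ the $\ell^2$ norm, it follows that
\begin{equation}\label{frame}
  \|Tz\|_{H^1}\le|z|,\qquad\|T_kz\|_{L^2}\le C2^{-k}|z|,\qquad\|T_kz\|_{L^\infty}\le C\max_{a\in J_k}|z_a| .
\end{equation}
The map $T$ need not be injective, which does no harm.

Let $\xi_a$ be independent standard Gaussians. Then $\sum_{k\le K}T_k\xi$ is the free field with a smooth momentum cutoff. Its variance at a point is a constant $\nu_K=O(K)$. The cutoff version of $Z$ is a finite-dimensional integral over the coordinates of level at most $K$:
\begin{equation}\label{ZK}
  Z_K(\lambda)=\int O(Tz)\,e^{-\lambda(z^2/2+V_K(z))}\prod_a\sqrt{\frac\lambda{2\pi}}\,\dd z_a,
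  \qquad V_K(z)=\int_\TT\bigl(e^{-\frac12g^2\nu_K\partial_\phi^2}P\bigr)(Tz).
\end{equation}
Here $z^2=\sum z_a^2$. By Nelson's theorem, $Z_K(\lambda)\to Z(\lambda)$ for $\lambda>0$.

We call a coordinate \define{low} if its level is at most $k_0$, and \define{high} if its level lies in $(k_0,K]$. The number $m$ of low coordinates is even. The integer $k_0$ will be large, and in particular $O(Tz)$ will depend only on the low coordinates. \emph{No constant below depends on $K$ or $\lambda$.} Constants that may depend on $k_0$ are written $C_*$. We write $o(1)$ for a quantity that tends to zero, uniformly, as $k_0\to\infty$.

Put $\theta=\pi/(4n)$ and $c_1=\frac1{16}\sin\theta$, and let
\[
  \Sigma=\{\lambda=|\lambda|e^{i\omega}:\ |\lambda|>k_0,\ -\tfrac\pi2-\theta<\omega<\theta\},\qquad g=|\lambda|^{-1/2}e^{-i\omega/2}.
\]
On $\Sigma$ we have
\begin{equation}\label{angles}
  \cos(\omega+2\theta),\quad\cos(\omega+n\theta),\quad\cos(\tfrac\omega2+\theta)\ \ge\ \sin\theta .
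\end{equation}
For $\lambda>0$ we may rotate every coordinate in \eqref{ZK} to $e^{i\theta}\RR$. By \eqref{angles}, for $\lambda\in\Sigma$ the integrand has Gaussian decay at any bounded distance from this contour. So the rotated integral continues $Z_K$ to $\Sigma$. Reflection continues it to $\Sigma\cup\Sigma^*$, where $\Sigma^*$ is the complex conjugate sector.

Let $F$ be an entire function of the high coordinates, bounded on each set at bounded distance from the rotated contour. Write
\[
  I(F)=\int e^{-\lambda z^2/2}F(z)\prod_{a\text{ high}}\sqrt{\frac\lambda{2\pi}}\,\dd z_a,\qquad z_a\in e^{i\theta}\RR .
\]
From now on $\xi$ has only high coordinates. Let $\Omega$ be the event that $|g\xi_a|\le k(a)$ for all high $a$. Call a pair $(\rho,y)$ of high vectors \define{admissible} if $\rho$ is real and $|y_a|\le2k(a)$ for all $a$. Put
\[
  F^\sharp(\xi)=\sup_{(\rho,y)\text{ admissible}}e^{-c_1|\lambda|(|\rho|^2+|y|^2)}\,\bigl|F(g\xi+e^{i\theta}\rho+y)\bigr|\ \ge\ |F(g\xi)| .
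\]

\begin{lemma}\label{bent}
For $\lambda\in\Sigma$,
\[
  \bigl|I(F)-\EE[1_\Omega F(g\xi)]\bigr|\le Ce^{-c_1|\lambda|}\,\EE[1_\Omega F^\sharp].
\]
\end{lemma}

\begin{proof}
By Cauchy's theorem, move each $z_a$ to the contour consisting of the segment $e^{-i\omega/2}[-k(a),k(a)]$ and the two rays
\[
  z_a=\pm k(a)e^{-i\omega/2}+e^{i\theta}\rho_a,\qquad\pm\rho_a\ge0 .
\]
On the segment put $z_a=g\xi_a$. The weight there is the standard Gaussian measure in $\xi_a$. On the rays, \eqref{angles} gives
\[
  |e^{-\lambda z_a^2/2}|\le e^{-8c_1|\lambda|(k(a)^2+\rho_a^2)} .
\]

Split the integral according to the set $B$ of coordinates that lie on rays. The term $B=\emptyset$ is $\EE[1_\Omega F(g\xi)]$. In any other term, take absolute values. For each $a\in B$, insert an auxiliary Gaussian $\xi_a$ by means of $1\le2\,\PP(|g\xi_a|\le k(a))$, and put $y_a=\pm k(a)e^{-i\omega/2}-g\xi_a$. For $a\notin B$ put $\rho_a=y_a=0$. Then $\xi\in\Omega$, the pair $(\rho,y)$ is admissible, and $z=g\xi+e^{i\theta}\rho+y$. Therefore
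\[
  |F(z)|\le F^\sharp(\xi)\prod_{a\in B}e^{4c_1|\lambda|(k(a)^2+\rho_a^2)} .
\]
Integrating over the $\rho_a$ bounds the term by $\EE[1_\Omega F^\sharp]\prod_{a\in B}Ce^{-4c_1|\lambda|k(a)^2}$. The sum of these products over $B\ne\emptyset$ is at most $e^X-1$, where
\[
  X=C\sum_{k\ge1}4^ke^{-4c_1|\lambda|k^2}\le Ce^{-c_1|\lambda|}.\qedhere
\]
\end{proof}

The bending barely affects the $L^n$ norm. If $(\rho,y)$ is admissible, interpolating the last two bounds in \eqref{frame} gives $\|T_ky\|_{L^n}\le Ck2^{-2k/n}|y|^{2/n}$. Summing over $k>k_0$, we get
\begin{equation}\label{ysmall}
  \|Ty\|_{L^n}^n\le o(1)\,|y|^2 .
\end{equation}

\subsection{Wick powers}\label{wicksub}

Fix $\sigma\in(0,1)$ so small that $n':=\bigl(\frac{1-\sigma}n+\frac\sigma2\bigr)^{-1}$ exceeds $n-1$. Let $\Delta_i$ be Littlewood--Paley projections, and put $\|F\|_{-\sigma}=\sup_i2^{-i\sigma}\|\Delta_iF\|_{L^\infty}$. For $k\ge k_0$ let $\Phi_k=\sum_{k_0<i\le\min(k,K)}T_i\xi$. Its Wick powers are taken with respect to its own variance. Define
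\[
  \mm=\max_{1\le l\le n}\|\wick{\Phi_K^l}\|_{-\sigma}^{1/l},\qquad M=|g|\,\mm .
\]
The next lemma adapts Nelson's argument to the event $\Omega$.

\begin{lemma}\label{wicklemma}
Given $A>0$ and $q\ge2$, for all sufficiently large $k_0$ and all $|\lambda|\ge1$,
\[
  \EE\,e^{A\mm^2}+\EE\bigl[1_\Omega\,e^{A|\lambda|(M^2+M^q)}\bigr]\le C .
\]
\end{lemma}

\begin{proof}
Let $X_{k,l}=\wick{\Phi_K^l}-\wick{\Phi_k^l}$. Its covariance is $l!$ times the difference of the $l$th powers of the covariances of $\Phi_K$ and $\Phi_k$. Write $\langle p\rangle=(1+|p|^2)^{1/2}$. Up to a constant, the Fourier coefficients of this covariance are bounded by the convolution of $2^{-\sigma k}\langle p\rangle^{\sigma-2}$ with $l-1$ copies of $\langle p\rangle^{-2}$. That is at most $C2^{-\sigma k}\langle p\rangle^{3\sigma/2-2}$. So
\[
  \EE|\Delta_iX_{k,l}(x)|^2\le C2^{-\sigma k}2^{3\sigma i/2}.
\]
Now use Gaussian hypercontractivity, and Bernstein's inequality $\|\Delta_iF\|_{L^\infty}\le C2^{2i/s}\|\Delta_iF\|_{L^s}$ with $s\ge16/\sigma$. They give $(\EE\|X_{k,l}\|_{-\sigma}^s)^{1/s}\le Cs^{l/2}2^{-\sigma k/2}$, and therefore
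\begin{equation}\label{tail}
  \PP\bigl(\|X_{k,l}\|_{-\sigma}^{1/l}>t\bigr)\le C\exp\bigl(-c\,2^{\sigma k/n}t^2\bigr).
\end{equation}
Since $\Phi_{k_0}=0$, the case $k=k_0$ bounds $\EE e^{A\mm^2}$ for large $k_0$.

On $\Omega$, \eqref{frame} gives $\|g\Phi_k\|_{L^\infty}\le Ck^2$. Also $\Phi_k$ has variance $O(k)$. So $\|g^l\wick{\Phi_k^l}\|_{-\sigma}\le(C_1k^2)^l$ on $\Omega$. Given $t>0$, take
\[
  k=\max\bigl(k_0,\lfloor(t/2C_1)^{1/2}\rfloor\bigr).
\]
Whichever entry is the larger, $\|g^l\wick{\Phi_k^l}\|_{-\sigma}\le(t/2)^l$ on $\Omega$. So on $\Omega\cap\{M>t\}$ some $l$ has $|g|\,\|X_{k,l}\|_{-\sigma}^{1/l}>t/2$. By \eqref{tail},
\[
  \PP(\Omega,\ M>t)\le C\exp\bigl(-c|\lambda|2^{\sigma k/n}t^2\bigr).
\]
The factor $2^{\sigma k/n}$ is at least $2^{\sigma k_0/2n}$ times a function of $t$ that is at least $1$ and grows faster than any power. So for large $k_0$ the right-hand side is at most $Ce^{-2A|\lambda|(t^2+t^q)}$, for every $t>0$. This gives the second bound.
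\end{proof}

We also need deterministic bounds, of the kind used in \cite{BG}. For a complex $h\in H^1$ put
\[
  E(h)=\|h\|_{H^1}^2+\|h\|_{L^n}^n .
\]

\begin{lemma}\label{young}
There is $q=q(n)\ge n$ with the following property. Let $w$ be a polynomial of degree at most $n$ in a complex field $\phi_0\in H^1$, with coefficients in $C^1(\TT)$. Let $l\ge1$, $j\ge0$ and $j+l\le n$. Then
\[
  \Bigl|\int w\,h^jg^l\wick{\Phi_K^l}\Bigr|\le CM^l\bigl(\|h\|_{L^n}^{1-\sigma}\|h\|_{H^1}^\sigma\bigr)^j .
\]
If $j+l\ge2$, this is at most $\delta E(h)+C_\delta(M^2+M^q)$, for any $\delta>0$. The constants depend on $w$ only through bounds for $\|\phi_0\|_{H^1}$ and for the $C^1$ norms of the coefficients.
\end{lemma}

\begin{proof}
Since $\|\Delta_iv\|_{L^1}\le C\min(\|v\|_{L^1},2^{-i}\|v\|_{W^{1,1}})$, we have
\[
  \Bigl|\int Fv\Bigr|\le C\|F\|_{-\sigma}\|v\|_{L^1}^{1-\sigma}\|v\|_{W^{1,1}}^\sigma .
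\]
Take $v=wh^j$. The space $H^1$ embeds in $L^s$ for all finite $s$, and $j\le n-1$. So $\|v\|_{L^1}\le C\|h\|_{L^n}^j$ and $\|v\|_{W^{1,1}}\le C\|h\|_{H^1}^j$. This proves the first claim.

The quantity $H=\|h\|_{L^n}^{1-\sigma}\|h\|_{H^1}^\sigma$ satisfies $H^s\le CE(h)$ for $2\le s\le n'$. If $j=0$, the second claim is clear. If $j\ge1$, take $s=\min(2j,n')>j$. Young's inequality gives $M^lH^j\le\delta H^s+C_\delta M^{ls/(s-j)}$. The last exponent is at least $2$, and it takes only finitely many values.
\end{proof}

\subsection{The integral over the high modes is Borel summable}\label{highsub}

Fix $r\ge1$, and then take $k_0$ large depending on $r$. Let $u\in\CC^m$ denote the low coordinates, with $|u|<2r$. Let $T_>$ be the restriction of $T$ to the high coordinates. The high part of the classical equation is
\begin{equation}\label{fixedpoint}
  z=-T_>^t\,P'\bigl(T(u+z)\bigr).
\end{equation}
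The map $T_>^t:L^2\to\ell^2$ has norm at most $2^{-k_0}$, and $P':H^1\to L^2$ is Lipschitz on bounded sets. So the right-hand side is a contraction of $\{|z|\le1\}$. Its fixed point $z_K(u)=o(1)$ is holomorphic in $u$ and real for real $u$. The same holds for $K=\infty$, and $z_K\to z_\infty$ uniformly. Put
\[
  \phi_0=T(u+z_K(u)),\qquad f_K(u)=\tfrac12u^2+\tfrac12z_K(u)^2+V(\phi_0).
\]
Then $f_K\to f_\infty$ uniformly, $f_K\ge0$ for real $u$, and
\begin{equation}\label{fclose}
  f_K(u)=\tfrac12u^2+V(Tu)+o(1)\qquad(|u|<2r).
\end{equation}

Shift the high coordinates by $z_K(u)$. By \eqref{fixedpoint} and Cauchy's theorem,
\begin{equation}\label{AK}
  e^{-\lambda u^2/2}\,I\bigl(e^{-\lambda V_K(u+\,\cdot\,)}\bigr)=e^{-\lambda f_K(u)}A_K(u,\lambda),\qquad A_K=I(e^{-\lambda W}),
\end{equation}
where
\[
  W(z)=V_K(u+z_K(u)+z)-V(\phi_0)-\int P'(\phi_0)\,Tz .
\]

\begin{lemma}\label{stability}
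There are constants $C_0$, independent of $r$ and $k_0$, and $A$, independent of $k_0$, such that the following holds for large $k_0$. Let $\lambda\in\Sigma$, let $(\rho,y)$ be admissible, and put $z=g\xi+e^{i\theta}\rho+y$. Then for $|u|<2r$ and for all $v\in\RR^m$,
\begin{align}
  -\re\bigl(\lambda W(z)\bigr)&\le C_*+|\lambda|\bigl[c_1(|\rho|^2+|y|^2)+A(M^2+M^q)\bigr],\label{stabA}\\
  -\re\bigl(\lambda V_K(e^{i\theta}v+z)\bigr)&\le|\lambda|\bigl[C_0+c_1(|v|^2+|\rho|^2+|y|^2)+A(M^2+M^q)\bigr].\label{stabB}
\end{align}
\end{lemma}

\begin{proof}
Let $P_g=e^{-\frac12g^2\nu_{k_0}\partial_\phi^2}P$. Since $k_0|g|^2\le1$, its coefficients are bounded independently of $k_0$, and those of $P_g-P$ are $O(k_0|g|^2)$. With $h=T(e^{i\theta}\rho+y)$, the binomial formula for Wick powers gives
\begin{equation}\label{expand}
  V_K(u+z_K(u)+z)=\sum_{j+l\le n}\frac1{j!\,l!}\int P_g^{(j+l)}(\phi_0)\,h^jg^l\wick{\Phi_K^l}.
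\end{equation}
To obtain $W(z)$, replace $P_g$ by $P_g-P$ in the terms with $j+l\le1$. There are four kinds of terms.
\begin{itemize}
\item \emph{The term $j=n$.} Since $T\rho$ is real, \eqref{angles} and Young's inequality give the pointwise bound $\re(e^{i\omega}h^n)\ge c|h|^n-C|Ty|^n$. By \eqref{ysmall},
\[
  \re\Bigl(e^{i\omega}p_n\int h^n\Bigr)\ge c_2\|h\|_{L^n}^n-o(1)|y|^2,\qquad c_2>0 .
\]
\item \emph{The terms with $l=0$ and $2\le j<n$.} Each is at most $C\|h\|_{L^n}^j\le\delta\|h\|_{L^n}^n+C_\delta\|h\|_{L^n}^2$ in absolute value. All frequencies of $h$ are at least $2^{k_0}$, so $\|h\|_{L^n}\le o(1)\|h\|_{H^1}$.
\item \emph{The terms with $l\ge1$ and $j+l\ge2$.} By Lemma~\ref{young}, each is at most $\delta E(h)+C_\delta(M^2+M^q)$.
\item \emph{The terms with $j+l\le1$.} After multiplication by $\lambda$, they are at most
\[
  Ck_0(1+M+\|h\|_{H^1})\le C_*+M^2+\delta\|h\|_{H^1}^2 .
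\]
\end{itemize}
We have $\|h\|_{H^1}^2\le2(|\rho|^2+|y|^2)$. Taking $\delta$ small compared with $c_1$ and $c_2$, and then $k_0$ large, proves \eqref{stabA}.

For \eqref{stabB}, use the expansion \eqref{expand} with $\phi_0=0$ and $h=T(e^{i\theta}(v+\rho)+y)$. The first and third estimates are unchanged. The terms with $l=0$ and $j<n$ are at most $\delta\|h\|_{L^n}^n+C_\delta$. The term with $j=0$ and $l=1$ is at most $C(1+M^2)$. None of these constants involves $r$ or $k_0$.
\end{proof}

\begin{prop}\label{highprop}
For large $k_0$, the function $A_K$ extends holomorphically to $\{|u|<2r\}\times(\Sigma\cup\Sigma^*)$. There are holomorphic functions $\alpha_{K,i}(u)$ such that on this set, for all $N\ge0$,
\[
  \Bigl|A_K(u,\lambda)-\sum_{i<N}\alpha_{K,i}(u)\lambda^{-i}\Bigr|\le C_*^{N+1}N!\,|\lambda|^{-N}.
\]
The series $\sum_i\alpha_{K,i}\lambda^{-i}$ is the formal integral at $z=0$ corresponding to $I(e^{-\lambda W})$.
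\end{prop}

\begin{proof}
Let $\lambda\in\Sigma$, and put $w(g)=g^{-2}W(g\xi)$. By \eqref{stabA} and Lemmas~\ref{bent} and~\ref{wicklemma},
\begin{equation}\label{mainterm}
  \bigl|A_K-\EE[1_\Omega e^{-w(g)}]\bigr|\le C_*e^{-c_1|\lambda|},\qquad\EE\bigl[1_\Omega|e^{-w(g)}|^2\bigr]\le C_* .
\end{equation}

Fix $\xi$. Formula \eqref{expand} with $h=0$ shows that $w$ is a polynomial in $g$. Let $\varrho=\min(k_0^{-1/2},\mm^{-1})$. By Lemma~\ref{young}, after increasing $A$ independently of $k_0$, we have $|w|\le C_*+A\mm^2$ on the complex disc $|g|\le\varrho$. So the Taylor coefficients in $e^{-w(g)}=\sum_i\beta_ig^i$ satisfy $|\beta_i|\le H\varrho^{-i}$, where $H=C_*e^{A\mm^2}$. Treating the cases $|g|\le\varrho/2$ and $|g|>\varrho/2$ separately gives
\[
  \Bigl|1_\Omega e^{-w(g)}-\sum_{i<2N}\beta_ig^i\Bigr|
  \le\Bigl(\frac{2|g|}\varrho\Bigr)^{2N}\bigl(2H+1_\Omega|e^{-w(g)}|\bigr)+2H\,1_{\Omega^c}.
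\]
By Lemma~\ref{wicklemma}, $\EE H^2\le C_*$ and $\EE\varrho^{-4N}\le C_*^{N+1}N!^2$. Also $\PP(\Omega^c)\le C\sum_{k\ge1}4^ke^{-|\lambda|k^2/2}\le Ce^{-c|\lambda|}$. Take expectations, and use \eqref{mainterm}, the Cauchy--Schwarz inequality and $e^{-c|\lambda|}\le N!\,(c|\lambda|)^{-N}$.

The function $w$ is invariant under $(g,\xi)\mapsto(-g,-\xi)$, so $\EE\beta_i=0$ for odd $i$. We obtain the claimed bound on $\Sigma$, with $\alpha_{K,i}=\EE\beta_{2i}$. Expanding in $g$ and integrating term by term in this way is the definition of the formal integral.

For $\lambda>0$ the contour can be rotated back to the real one, so $A_K(u,\lambda)=\overline{A_K(\bar u,\bar\lambda)}$. This formula extends $A_K$, and the bound, to $\Sigma^*$.
\end{proof}

By Montel's theorem we may pass to a subsequence of $K$ along which $A_K\to A_\infty$ and $\alpha_{K,i}\to\alpha_i$ locally uniformly. The limits satisfy the same bounds, on a sector of opening greater than $\pi$. The Watson--Nevanlinna theorem \cite{Sok}, applied uniformly in $u$, now gives the following. The series $\alpha(u,\zeta)=\sum_i\alpha_i(u)\zeta^i/i!$ continues holomorphically to $\{|u|<2r\}\times\{\dist(\zeta,\RR_+)<\delta\}$ for some $\delta>0$. It is $O(e^{C_*|\zeta|})$ there, and for large $\re\lambda$,
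\begin{equation}\label{watson}
  A_\infty(u,\lambda)=\lambda\int_0^\infty e^{-\lambda\zeta}\alpha(u,\zeta)\,\dd\zeta .
\end{equation}

\subsection{Proof of Theorem~\ref{qftthm}}\label{qftproof}

Fix $R>0$. We choose $r$ large depending on $R$, and then $k_0$ large depending on $r$.

\medskip\noindent\emph{Step 1: large low modes.} In the rotated integral \eqref{ZK} write $u=e^{i\theta}v$. By \eqref{angles}, \eqref{stabB} and Lemmas~\ref{bent} and~\ref{wicklemma}, for $\lambda\in\Sigma$,
\[
  \bigl|e^{-\lambda u^2/2}\,I(e^{-\lambda V_K(u+\,\cdot\,)})\bigr|\le Ce^{|\lambda|(C_0-7c_1|v|^2)} .
\]
Integrating over $v$ gives $|Z_K|\le C_*e^{C_0|\lambda|}$. By Vitali's theorem, $Z$ continues to $\Sigma\cup\Sigma^*$, where $Z_K\to Z$ and
\begin{equation}\label{exptype}
  |Z(\lambda)|\le C_*e^{C_0|\lambda|}.
\end{equation}
We take $6c_1r^2\ge C_0+R$. Then the region $|v|>r$ contributes at most $C_*e^{-R|\lambda|}$ to $Z_K$.

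\medskip\noindent\emph{Step 2: return to real low modes.} The integrand is holomorphic in $u$. By Stokes' theorem, its integral over $\{e^{i\theta}v:|v|\le r\}$ equals its integral over the real ball $|u|\le r$ plus its integral over the collar
\[
  \{e^{i\vartheta}v:\ |v|=r,\ 0\le\vartheta\le\theta\}.
\]
On the collar, the function $f^0(u)=\frac12u^2+V(Tu)$ equals $\frac12e^{2i\vartheta}r^2+\sum_le^{il\vartheta}\int p_l(Tv)^l$. We have $\cos n\vartheta\ge\frac12$, $\sin n\vartheta\ge n\vartheta/2$ and $|\sin l\vartheta|\le l\vartheta$. So the top-degree term controls the lower ones, and
\[
  \re f^0\ge r^2/4-C,\qquad\im f^0\ge\vartheta\,(r^2/2-C),
\]
with $C$ independent of $r$ and $k_0$. We take $r^2/4-C\ge R+1$.

By \eqref{fclose}, $f_K-f^0=o(1)$ on $|u|<2r$. This difference is real at $\vartheta=0$. So by Cauchy's estimate in $\vartheta$, its imaginary part on the collar is $o(1)\,\vartheta$. Thus $\re f_K\ge R$ and $\im f_K\ge0$ on the collar. If $\re\lambda>k_0$ and $\im\lambda\le0$, it follows that
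\[
  \re(\lambda f_K)=\re\lambda\,\re f_K-\im\lambda\,\im f_K\ge R\re\lambda .
\]
By Proposition~\ref{highprop}, $A_K$ is bounded. Combining this with \eqref{AK} and Step 1, we get
\[
  \Bigl|Z_K(\lambda)-\Bigl(\frac\lambda{2\pi}\Bigr)^{m/2}\int_{u\in\RR^m,\,|u|\le r}O(Tu)\,e^{-\lambda f_K}A_K\,\dd u\Bigr|
  \le C_*|\lambda|^{m/2}e^{-R\re\lambda}.
\]
By reflection the same holds for $\im\lambda\ge0$. Let $K\to\infty$ along our subsequence, and use \eqref{watson}. We obtain a model of $Z$ below $R$, with phase $f=f_\infty$, exponent $j=m/2$, amplitude $(2\pi)^{-m/2}O(Tu)\,\alpha(u,\zeta)$, and domain
\[
  Q=\{u\in\RR^m:|u|<r,\ f(u)<R\}.
\]
The map $f:Q\to[0,R)$ is proper because $f\ge R$ on $|u|=r$.

\medskip\noindent\emph{Step 3: critical points.} The critical points of $\frac12X^2+V(TX)$ on real $\ell^2(J)$ correspond bijectively to classical fields, by $\phi=TX$ and $X=-T^tP'(\phi)$. Since $TT^t=\Cc$, we have $|X|=\|\phi\|_{H^1}$, so the critical value is $\Aa(\phi)$. The Hessian $1+T^tP''(\phi)T$ has the same eigenvalues other than $1$ as $1+\Cc^{1/2}P''(\phi)\Cc^{1/2}$. So index and nullity are preserved as well.

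If $\Aa(\phi)<R$, then $|X|^2<2R<r^2$, and the high part of $X$ is $o(1)$. Hence $X=u+z_\infty(u)$ for a critical point $u\in Q$ of $f$. Conversely, by \eqref{fixedpoint}, each critical point of $f$ gives such an $X$. The high block of the Hessian is $1+o(1)$, and the Hessian of $f$ is its Schur complement. So the critical points of $f$ in $Q$ are the classical fields of action less than $R$, with the same indices and nullities.

\medskip\noindent\emph{Step 4: diagrams.} Let $p$ be a nondegenerate critical point of $f$, corresponding to $\phi$. For large $K$ there are nondegenerate critical points $p_K\to p$ of $f_K$. Since $f_K$ and the $\alpha_{K,i}$ converge with all their derivatives, $U_p$ is the coefficientwise limit of
\[
  \Bigl(\frac\lambda{2\pi}\Bigr)^{m/2}\int_{p_K}^{\formal}O(Tu)\,e^{-\lambda f_K(u)}\sum_i\alpha_{K,i}(u)\lambda^{-i}\,\dd u .
\]
In finite dimensions, stationary phase may be applied to one group of variables at a time. So by Proposition~\ref{highprop}, this is the formal integral of \eqref{ZK} at $p_K+z_K(p_K)$.

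Let $\phi_K$ be the corresponding field and $\Cc_K=\sum_{k\le K}\chi_k^2\,\Cc$. The Wick counterterm of the quadratic vertex turns $\det$ into $\det_2$. The other counterterms subtract $\Cc_K(x,x)$ from each self-contraction. So the formal integral is \eqref{Uphi} with $\phi$, $\Cc$ and $G_\phi$ replaced by $\phi_K$, $\Cc_K$ and
\[
  G_K=\Cc_K-\Cc_K\bigl(1+P''(\phi_K)\Cc_K\bigr)^{-1}P''(\phi_K)\,\Cc_K ,
\]
and with action $f_K(p_K)$.

Now $\phi_K=-\Cc_KP'(\phi_K)$ tends to $\phi$ in $H^1$, hence in $H^2$, hence uniformly. Also $\Cc_K\to\Cc$ in operator norm, and $\Cc_K(x,\cdot)\to\Cc(x,\cdot)$ in $L^s$ for every finite $s$, uniformly in $x$. Therefore $G_K-\Cc_K\to G_\phi-\Cc$ uniformly on $\TT\times\TT$. The determinant converges, and by H\"older's inequality so does each diagram. Thus $U_p=U_\phi$.

\medskip\noindent\emph{Step 5: conclusion.} A classical field satisfies $\|\phi\|_{H^1}^2=-\int\phi P'(\phi)\le C$, so the classical actions are bounded. Since $R$ is arbitrary, Proposition~\ref{modelprop} gives every assertion except the one about growth.

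For that, choose $\lambda_0$ and $N$ large. Then $\widehat Z$ is the $N$th derivative of
\[
  \frac1{2\pi i}\int_{\re\lambda=\lambda_0}e^{\lambda s}\lambda^{-N}Z(\lambda)\,\dd\lambda .
\]
For large real $s$, the integrand is $O(|\lambda|^{-2})$ on this line. By \eqref{exptype}, it is also $O(|\lambda|^{-2})$ on the rays $\lambda_0+e^{\pm i(\pi+\theta)/2}\RR_+$, and it has exponential type in between. The Phragm\'en--Lindel\"of theorem lets us move the contour to these rays. The new integral is holomorphic, with exponential growth, in $|\arg(s-s_1)|<\theta/4$ for large $s_1$.\qed

\Section{When one series is enough, and when it is not}\label{corsec}

We end by applying the theorems to ordinary perturbation theory, which keeps only the minima of the action.

\begin{cor}\label{onesolution}
In either setting of the Main Theorem, suppose that there is exactly one real classical solution, and that it is nondegenerate. Then its Borel transform continues analytically along the whole half-line to the right of its action, and its Borel sum is $Z$.
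\end{cor}

\begin{proof}
The solution minimizes the action, so its index is zero. Let $S$ be its action. Both $\widehat Z$ and $\Bb U$ vanish to the left of $S$, and their difference is analytic near $S$. So they agree near $S$, and $\widehat Z$ is the required continuation.
\end{proof}

This applies, for all times and endpoints, on $\RR^d$ with $b=0$ and any convex analytic $c$ that is bounded below. It also applies to $P(\phi)_2$ whenever $P$ is convex in $\phi$. In these cases the action has positive-definite Hessian everywhere. For two-dimensional theories on a torus, the corollary proves the criterion argued for on physical grounds in \cite{SSV}.

\begin{cor}\label{obstruction}
In either setting, with $O=1$ in the second, let $s_0<s_1$ be the two smallest classical actions. Suppose that the solutions at these levels are nondegenerate, and that only one solution $\gamma_1$ has action $s_1$. Let $U_{\min}$ be the sum of the formal terms of action $s_0$. Then $\Bb U_{\min}$ continues analytically along $(s_0,s_1)$.
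\begin{enumerate}
\item If $\gamma_1$ has even index, the continuation extends analytically across $s_1$.
\item If $\gamma_1$ has odd index, the continuation is singular at $s_1$, with singular part $\Bb U_{\gamma_1}$. In particular $U_{\min}$ has zero radius of convergence and is not Borel summable by itself, and it determines every coefficient of $U_{\gamma_1}$.
\end{enumerate}
\end{cor}

\begin{proof}
As before, the continuation is $\widehat Z|_{(s_0,s_1)}$. Just to the left of $s_1$ it equals $\Bb U_{\gamma_1}$ plus a function analytic at $s_1$. For even index, $\Bb U_{\gamma_1}$ vanishes there. For odd index, its terms are poles, logarithmic terms or half-integer powers, and the first is nonzero. Their coefficients are determined by the function. Finally, the Borel transform of a convergent series has no singularity to the right of $s_0$.
\end{proof}

For example, take the double well
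\[
  \Aa(\phi)=\int_\TT\tfrac12|\nabla\phi|^2+\tfrac14(\phi^2-1)^2,\qquad\ell<2\pi .
\]
A classical field solves $-\Delta\phi=\phi-\phi^3$. Let $\bar\phi$ be its mean. Multiplying by $\phi-\bar\phi$, and using the monotonicity of the cube and Poincar\'e's inequality, we get
\[
  \|\nabla\phi\|_{L^2}^2\le\|\phi-\bar\phi\|_{L^2}^2\le(\ell/2\pi)^2\|\nabla\phi\|_{L^2}^2 .
\]
So $\phi$ is constant. The solutions are the nondegenerate minima $\pm1$, of action $0$, and the nondegenerate saddle $0$, of action $\ell^2/4$ and index one. The Borel transform of $U_{+1}+U_{-1}$ is therefore analytic on $(0,\ell^2/4)$. As $s\uparrow\ell^2/4$ it is asymptotic to
\[
  \frac{|{\det}_2(1-2\Cc)|^{-1/2}}{\pi\,(\ell^2/4-s)} .
\]
So the low-temperature expansion of this model diverges and is not Borel summable. By Theorem~\ref{qftthm}, the sum $U_{+1}+U_{-1}+U_0$ is Borel summable, and its sum is the exact partition function.

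\end{document}
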